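# Bounded critical norm implies scattering for the non-radial focusing wave equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\partial_t^2u-\Delta u=\pm|u|^{p-1}u$ on $\mathbb R^{1+3}$ for every real $p>3$, $p\ne5$. Without any symmetry assumption, we prove that a solution whose trajectory is precompact modulo scaling and translation is zero. Hence every solution that stays bounded in the critical Sobolev space is global and scatters. For $p>5$ this proves the three-dimensional case of a conjecture of Duyckaerts, Kenig and Merle.

## 1. Introduction

We study real-valued solutions of
$$\Box u:=\partial_t^2u-\Delta u=F(u):=\iota|u|^{p-1}u,\qquad x\in\mathbb R^3,\tag{1}$$
where $\iota=1$ (focusing) or $\iota=-1$ (defocusing). Put
$$\alpha=\tfrac2{p-1},\qquad s=\tfrac32-\alpha,\qquad \mathcal H^a=\dot H^a\times\dot H^{a-1},\qquad \vec u=(u,u_t).$$
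We write $\|\cdot\|_a$ for the norm of $\mathcal H^a$. The scale-invariant space is $\mathcal H^s$.

A solution with maximal interval $I=(T_-,T_+)$ has the *compactness property* if there are $\lambda(t)>0$ and $x(t)\in\mathbb R^3$ such that the pairs
$$\phi_t=\big(\lambda(t)^\alpha u(t,x(t)+\lambda(t)\,\cdot),\ \lambda(t)^{\alpha+1}u_t(t,x(t)+\lambda(t)\,\cdot)\big),\qquad t\in I,$$
form a precompact subset of $\mathcal H^s$.

**Theorem 1.** *Let $p>3$, $p\ne5$ and $\iota=\pm1$. The only solution of (1) with the compactness property is $0$.*

**Theorem 2.** *For the same $p$ and $\iota$, suppose that $\sup_{0\le t<T_+}\|\vec u(t)\|_s<\infty$. Then $T_+=\infty$, and $u$ scatters in $\mathcal H^s$ to a free wave as $t\to\infty$.*

### Previous results

- **$p>5$, defocusing.** Theorem 2 is due to Kenig–Merle [KM] for radial solutions, and to Killip–Visan [KV] without symmetry when $p$ is an odd integer.
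- **$p>5$, focusing.** Duyckaerts–Kenig–Merle [DKM1] proved the radial case; Duyckaerts–Yang [DY] refined it. Without symmetry, [DKM2, §3] shows that solutions with the compactness property are global, and conjectures that they vanish.
- **$3<p<5$.** Shen [Sh] proved the radial case. Dodson–Lawrie–Mendelson–Murphy [DLMM] proved the non-radial defocusing case. They point out that their exclusion of solutions travelling at the speed of light needs the defocusing sign.

**What is new** is the non-radial focusing case, for both $3<p<5$ and $p>5$. The proof also removes the restriction to odd integers in [KV].

Both theorems fail for $p=5$, $\iota=1$, because of stationary solutions. A proof of the rigidity conjecture appropriate to that exponent is announced in [C], which we do not use. We do not treat $p=3$ or higher dimensions.

### Method

We follow the scheme of Miao–Zhang–Zheng [MZZ] and Dodson–Lawrie [DL]. A solution with the compactness property emits no radiation, so it is a Duhamel integral both from the future and from the past. Using both formulas places it in the energy space, where virial identities apply.

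Those papers use radial Sobolev inequalities to control the pairing of the two formulas. We instead take the Radon transform and choose, *for each null plane separately*, which formula to use (§3). This is related to channels of energy [DKM1] and to the analysis of non-radiative waves in [CL].

The focusing sign causes two further difficulties.

- For $p<5$ we must exclude motion at the speed of light. We use the energy–momentum flux through null planes, whose sign does not depend on $\iota$ (§4).
- For $p>5$ the virial identities give no contradiction. We show that the solution stays near a timelike line (§6). We then extract a stationary solution using an invariant measure and a Carleman inequality (§7).

## 2. Preliminaries

Write $\partial=\nabla_{t,x}$ and let $U(t)$ be the free wave group. Set
$$\sigma=s\ \text{ if }p<5,\qquad \sigma=\tfrac23\ \text{ if }p>5,$$
$$S=L^{2(p-1)}_{t,x},\qquad X=L_t^{2/\sigma}L_x^{2/(1-\sigma)},\qquad Y=L_t^{2/(1+\sigma)}L_x^{2/(2-\sigma)}.$$
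The inequalities of Hölder and Sobolev give
$$\|Vz\|_Y\le\|V\|_{L^2_{t,x}}\|z\|_X,\qquad \int|f|^{p+1}\lesssim\|\nabla f\|_{L^2}^2\|f\|_{\dot H^s}^{p-1}.\tag{2}$$
A pair $(q,r)$ with $q>2$ and $\frac1q+\frac1r\le\frac12$ is *admissible of level* $\frac32-\frac1q-\frac3r$.

We quote three standard facts. For (S) and (L) see [KM, §2], [KV, §2] and [DLMM, §2].

**(S) Strichartz estimates.** If $\Box z=f+g$ and $(q,r)$ is admissible of level $\sigma$, then
$$\sup_t\|\vec z\|_\sigma+\|z\|_{L^qL^r}\lesssim\|\vec z(t_0)\|_\sigma+\|f\|_Y+\|g\|_{L^1\dot H^{\sigma-1}}.$$
If $z$ has frequencies $\sim K$, the right side also bounds $K^{\sigma-a}\|(z,K^{-1}\partial z)\|_{L^qL^r}$ for admissible pairs of any level $a$.

**(L) Local theory.** Data in $\mathcal H^s$ have a unique maximal solution. On compact subintervals of its lifespan, its admissible norms of level $s$ with $r<\infty$ are finite. The solution map is defined near each datum and continuous into $C_t\mathcal H^s\cap S$ on such intervals.

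There is $\eta_0>0$ such that data with $\|\phi\|_s<\eta_0$ give global scattering solutions. These satisfy $\sup_t\|\vec u\|_s+\|u\|_{S(\mathbb R)}\lesssim\|\phi\|_s$ and depend continuously on $\phi$ in these norms. Finite speed of propagation holds.

**(R) Concentration compactness.** If the conclusion of Theorem 2 fails for some bounded solution, then there is a nonzero solution with the compactness property.

Fact (R) is the Kenig–Merle reduction; see [KM, §4], [KV, §1.1], [DLMM, §3] and [DKM2, §§1, 3]. It uses only profile decomposition and stability, and is the same for both signs. It reduces Theorem 2 to Theorem 1 and is not used again.

### The hull

Suppose from now on that $u_*\ne0$ has the compactness property. Let $\mathcal K$ be the closure of its set $\{\phi_t\}$, and let $\mathcal M$ be the set of translates and rescalings of elements of $\mathcal K$. A *$\mathcal K$-solution* is a maximal solution with data in $\mathcal M$.

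**Lemma 1.** *We have $0\notin\mathcal K$, and $\mathcal M$ is closed and invariant under the flow. Thus every $\mathcal K$-solution $u$ has parameters $\lambda(t),x(t)$ with $\phi_t\in\mathcal K$. Moreover:*

(a) *There is $\delta>0$ such that $|t'-t|\le\delta\lambda(t)$ implies $t'\in I$, $\lambda(t')\sim\lambda(t)$ and $|x(t')-x(t)|\lesssim\lambda(t)$. In particular $\lambda\to0$ at a finite endpoint of $I$.*

(b) *$U(-t)\vec u(t)\rightharpoonup0$ in $\mathcal H^s$ as $t\to T_\pm$.*

*Proof.* Small data theory gives $0\notin\mathcal K$. A sequence in $\mathcal M$ whose parameters leave every compact subset of $(0,\infty)\times\mathbb R^3$ tends weakly to $0$, with norms bounded below. So a strongly convergent sequence in $\mathcal M$ has precompact parameters. Hence $\mathcal M$ is closed. It is the closure of the set of translates and rescalings of the $\vec u_*(t)$, so it is invariant by (L).

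Solutions with data in $\mathcal K$ exist on a common interval $[-\delta,\delta]$. Their values there form a compact subset of $\mathcal M$, which gives (a).

For (b), let $t_n\to T_\pm$ with $\phi_{t_n}\to\phi$. Approximate $\phi$ and the test function by pairs with Fourier transform in $C_c^\infty(\mathbb R^3\setminus0)$. If $\lambda(t_n)\to0$ or $\infty$, the pairing eventually vanishes. If $\lambda(t_n)\sim1$, then $|t_n|\to\infty$ by (a), and the dispersive estimate applies. ∎

### Cuts

A *cut* of a $\mathcal K$-solution $u$ is a pair $(t_0,\psi)$ with $t_0\in I$, $\psi\in C_c^\infty\times C_c^\infty$ and $\|\vec u(t_0)-\psi\|_s<\eta_0$. Its *exterior solution* is the small solution $v$ with $\vec v(t_0)=\vec u(t_0)-\psi$. By finite speed of propagation,
$$\operatorname{supp}(\vec u-\vec v)(t)\subset\{x:\operatorname{dist}(x,\operatorname{supp}\psi)\le|t-t_0|\}.\tag{3}$$

For $\eta<\eta_0$, choose a finite $\eta$-net for $\mathcal K$ in $C_c^\infty(B_R)^2$, where $R=R(\eta)$. Rescaling it gives, at every time $t_0$, a *standard cut of accuracy $\eta$*. This cut is supported in $B(x(t_0),R\lambda(t_0))$ and satisfies $\|\vec u(t_0)-\psi\|_s\le\eta$.

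### Differences

Let $\delta_hf=f(\cdot+h)-f$ for $h\in\mathbb R^3$. Since $0\le s-\sigma<1$, we have $\|\delta_h\phi\|_\sigma\lesssim|h|^{s-\sigma}\|\phi\|_s$.

**Lemma 2.** *Let $z$ solve (1) on an interval $J\ni t_0$, with $\|z\|_{S(J)}+\sup_J\|\vec z\|_s\le A$. Put $N_h=\|\delta_h\vec z(t_0)\|_\sigma$. Then*
$$\|\delta_hz\|_X+\sup_J\|\delta_h\vec z\|_\sigma\le C_AN_h,\qquad\|\delta_hF(z)\|_Y\le C_A\|z\|_S^{p-1}N_h.\tag{4}$$
*If moreover $z$ ranges over a precompact subset of $S(J)$, then for every $\varepsilon>0$, uniformly in $z$,*
$$\|\delta_hF(z)\|_Y\le\varepsilon N_h+C_\varepsilon|h|\qquad(|h|\le1).\tag{5}$$

*Proof.* We have $\Box\delta_hz=\delta_hF(z)=V_h\delta_hz$ with $|V_h|\lesssim|z|^{p-1}+|z(\cdot+h)|^{p-1}$.

The $X$ norm of $\delta_hz$ is finite on compact intervals. For $p<5$ this follows from (L). For $p>5$ we have $X=L^3L^6$ and $\delta_hz\in L^\infty\dot H^1$. Splitting $J$ into intervals of small $S$ norm, we obtain (4) from (S) and (2).

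In the precompact case, $|V_h|\le V'+C_\varepsilon1_B$ with $\|V'\|_{L^2}\le\varepsilon$ and $B$ a bounded box depending on $\varepsilon$. The term $V'$ contributes $O(\varepsilon N_h)$. For the other term, split at frequency $M$ and use Bernstein's inequality:
$$\|1_B\delta_hz\|_Y\le C_{A,B}\big(M^{-\sigma}N_h+M^{1+\alpha}|h|\big).$$
Take $M$ large. ∎

## 3. The two Duhamel formulas on null planes

Let $\mathcal Rf(r,\omega)=\int_{x\cdot\omega=r}f$ be the Radon transform. For $\phi=(\phi^0,\phi^1)$ define $\mathcal T\phi=\partial_r(\mathcal R\phi^1-\partial_r\mathcal R\phi^0)$ on $\mathbb R\times S^2$. Precisely, its Fourier transform in $r$ is
$$\widehat{\mathcal T\phi}(\rho,\omega)=i\rho\big(\hat\phi^1(\rho\omega)-i\rho\,\hat\phi^0(\rho\omega)\big).$$
For every weight $m\ge0$, the parallelogram law gives
$$\iint m(|\rho|)|\widehat{\mathcal T\phi}|^2\,d\rho\,d\omega=2\int m(|\xi|)\big(|\hat\phi^1|^2+|\xi|^2|\hat\phi^0|^2\big)d\xi.\tag{6}$$
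So $\mathcal T:\mathcal H^a\to L^2_\omega\dot H^{a-1}_r$ is a multiple of an isometry. It has three further properties.

- It turns $U(t)$ into the shift $r\mapsto r-t$.
- It turns translation by $h$ into the shift $r\mapsto r+h\cdot\omega$.
- If $\phi$ has compact support, $\mathcal T\phi(\cdot,\omega)$ is supported in $\omega\cdot\operatorname{supp}\phi$.

We also use the classical fact that indicators of intervals are uniformly bounded multipliers on $\dot H^b(\mathbb R)$ for $|b|<\frac12$. Hence functions of bounded variation are multipliers too.

We identify $(r,\omega)$ with the null plane $\{x\cdot\omega=t+r\}$. For a cut $(t_0,\psi)$ with exterior solution $v$, put
$$O_\pm=\{(r,\omega):\ \pm(r+t_0-x\cdot\omega)>0\ \text{ for all }x\in\operatorname{supp}\psi\},$$
$$\mathcal D_\pm=\int_0^{t_0}U(-t)(0,F(u))\,dt+\int_{t_0}^{T_\pm}U(-t)(0,F(v))\,dt.$$

**Lemma 3.** *$\mathcal T\vec u(0)=-\mathcal T\mathcal D_\pm$ on the open set $O_\pm$.*

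*Proof.* By (3), $\mathcal TU(-t)(\vec u-\vec v)(t)$ vanishes on $O_\pm$ whenever $\pm(t-t_0)\ge0$. Taking $t=t_0$ shows that $\mathcal TU(-t_0)\psi$ vanishes there.

Let $v_\pm=\lim_{t\to T_\pm}U(-t)\vec v(t)$. Letting $t\to T_\pm$ and using Lemma 1(b) shows that $\mathcal Tv_\pm$ also vanishes on $O_\pm$. Finally, Duhamel's formula gives $\vec u(0)+\mathcal D_\pm=U(-t_0)\psi+v_\pm$. ∎

**Proposition 4.** *If $p>5$, then $\mathcal K$ is bounded in $\mathcal H^{2/3}$.*

*Proof.* Let $\theta=s-\sigma\in(0,1)$ and
$$\|\phi\|_{(M)}=\|\min(1,M|\nabla|)^\theta\phi\|_\sigma\le M^\theta\|\phi\|_s.$$
By Plancherel's theorem,
$$\|\phi\|_{(M)}^2\sim M^{2\theta}\int_{|h|>M}\|\delta_h\phi\|_\sigma^2\,\frac{dh}{|h|^{3+2\theta}}.$$
Given $\phi\in\mathcal K$, take a standard cut $(0,\psi)$ of accuracy $\eta$ for the solution with data $\phi$. Then (S) and (4) give
$$\|\mathcal D_\pm\|_{(M)}\lesssim\eta^{p-1}\big(\|\phi\|_{(M)}+\|\psi\|_\sigma\big).$$
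By Lemma 3,
$$\mathcal T\phi=1_{|r|\le R}\mathcal T\phi-1_{r>R}\mathcal T\mathcal D_+-1_{r<-R}\mathcal T\mathcal D_-.$$

Since $0<s-1<\frac12$, the space $\dot H^{s-1}(\mathbb R)$ embeds in some $L^q$ with $q>2$. So the first term is bounded by $C_R$ in $L^2_\omega L^{6/5}_r\subset L^2_\omega\dot H_r^{-1/3}$.

By (6), $\|\cdot\|_{(M)}$ corresponds to a norm equivalent to
$$\inf_{g=g_1+g_2}\ \|g_1\|_{L^2\dot H^{-1/3}}+M^\theta\|g_2\|_{L^2\dot H^{s-1}}.$$
Sharp cutoffs in $r$ are bounded for this norm, uniformly in $M$. Therefore
$$\|\phi\|_{(M)}\le C_\eta+C\eta^{p-1}\|\phi\|_{(M)}.$$
Fix $\eta$ small, absorb the last term, and let $M\to\infty$. ∎

Call a null plane *free* for $u$ if it lies in $O_+\cup O_-$ for some cut of $u$.

**Proposition 5.** *If every null plane is free for every $\mathcal K$-solution, then $\sup_{\phi\in\mathcal K}\|\phi\|_{1+\sigma}<\infty$.*

*Proof.* Fix $\phi_*\in\mathcal K$. A standard cut at time $0$ covers $\{|r|\ge R\}$, and $[-R,R]\times S^2$ is compact. So finitely many sets $O_j$, each of the form $O_+$ or $O_-$ for a cut $(t_j,\psi_j)$, cover $\mathbb R\times S^2$.

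Choose a smooth partition of unity $\chi_j$, locally constant for large $|r|$, with $\operatorname{supp}\chi_j$ at positive distance from the complement of $O_j$.

By (L), the $(t_j,\psi_j)$ remain cuts for all solutions $u$ with data $\phi$ in a compact neighbourhood of $\phi_*$ in $\mathcal K$. These solutions form a compact set in $S([0,t_j])$. Their exterior solutions $v_j$ form a compact set in $S(\mathbb R)$. By (4), $\|\delta_h\vec v_j(t_j)\|_\sigma\lesssim\|\delta_h\phi\|_\sigma+|h|$.

For small $h$, Lemma 3 gives $\mathcal T\delta_h\phi=-\sum_j\chi_j\mathcal T\delta_h\mathcal D_j$. By (S) and (5),
$$\|\delta_h\phi\|_\sigma\le C\sum_j\big(\|\delta_hF(u)\|_{Y([0,t_j])}+\|\delta_hF(v_j)\|_{Y(\mathbb R)}\big)\le C'\varepsilon\|\delta_h\phi\|_\sigma+C_\varepsilon|h|.$$
The constant $C'$ does not depend on $\varepsilon$. Hence $\|\delta_h\phi\|_\sigma\lesssim|h|$, and so $\|\phi\|_{1+\sigma}\lesssim1$ near $\phi_*$. Compactness of $\mathcal K$ finishes the proof. ∎

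## 4. All null planes are free when $3<p<5$

**Proposition 6.** *If $3<p<5$, every null plane is free for every $\mathcal K$-solution.*

*Proof.* Suppose not. After a rotation and a translation, $\{x_1=t\}$ is not free for $u$. Use standard cuts of a fixed accuracy $\eta\ll\eta_0$. They show that
$$|x_1(t)-t|\le R\lambda(t)\qquad(t\in I).$$

**Step 1: $\lambda\sim1$.** Suppose that $\kappa_n=\lambda(t_n')/\lambda(t_n)\to0$. Assume $t_n'<t_n$; the other case is symmetric.

Let $v_n$ be the exterior solution of the standard cut at $t_n'$. By (3), $(\vec u-\vec v_n)(t_n)$ has compact support in $\{x_1\le t_n+2R\lambda(t'_n)\}$. It is within $C\eta$ of $\vec u(t_n)$.

Shift it by $-3R\lambda(t_n')e_1$. Since $\kappa_n\to0$ and $\mathcal K$ is compact, the same shift changes $\vec u(t_n)$ by $o(1)$ in $\mathcal H^s$. After mollification we obtain a cut at $t_n$ supported in $\{x_1<t_n\}$, a contradiction.

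Thus $\lambda\sim1$, $I=\mathbb R$ and $x_1(t)=t+O(1)$.

**Step 2: a long-time Strichartz estimate.** Estimates of this type go back to Dodson; compare [DLMM].

For dyadic $K$, let $u_{\le K}$ and $u_{>K}$ be the smooth Littlewood–Paley pieces, and put $u_K=u_{\le2K}-u_{\le K}$. By compactness,
$$\varepsilon_K:=\sup_t\|\min(1,|\nabla|/K)^{1-s}\vec u(t)\|_s\to0\qquad(K\to\infty).$$
Write $F(u)=F(u_{\le K})+f_1+f_2$, where $|f_1|\lesssim|u_{\le K}|^{p-1}|u_{>K}|$ and $|f_2|\lesssim|u_{>K}|^p$.

Call a compact interval $J$ *$K$-short* if $\int_J\|u_{\le K}\|_{L^\infty}^{p-1}dt\le K$. On such an interval,
$$\|f_1\|_{L^1L^2}+K^{-1}\|\nabla F(u_{\le K})\|_{L^1L^2}\lesssim K^{1-s}\varepsilon_K.\tag{7}$$
Recall that $\sigma=s$ here. By (S) and (2), $Z=\|u_{>K}\|_{S\cap X}$ satisfies $Z\lesssim\varepsilon_K+Z^p$. For $K\ge K_0$, a continuity argument gives $Z\lesssim\varepsilon_K$.

The dual space $Y'=L^{2/(1-s)}L^{2/s}$ is admissible of level $1-s$. The space $L^{p-1}L^\infty$ is admissible of level $s+\frac1{p-1}$. Applying (S) to $u_K$, we get on $K$-short intervals
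$$\|f_2\|_Y\lesssim1,\qquad\|u_K\|_{L^{p-1}L^\infty}\lesssim\varepsilon_KK^{\frac1{p-1}},\qquad\|\partial u_K\|_{Y'}\lesssim K^{2-2s}.\tag{8}$$

Let $T$ be large and dyadic. For $K_0\le K\le T$ put
$$\beta_K=T^{\frac1{p-1}}+\|u_{\le K}\|_{L^{p-1}([0,T];L^\infty)}.$$
The interval $[0,T]$ splits into $n_K\lesssim\beta_K^{p-1}/K$ intervals that are $K$-short. Summing (8) over them gives $\beta_{2K}\le(1+C\varepsilon_K)\beta_K$. Also $\beta_{K_0}^{p-1}\lesssim T$ by Bernstein's inequality. Since $\varepsilon_K\to0$, for every $\varepsilon>0$ we obtain
$$n_K\lesssim_\varepsilon T^{1+\varepsilon}/K.\tag{9}$$
Consequently $w=u_{\le T}$ satisfies
$$\|\partial w\|_{Y'([0,T])}\lesssim T^{\frac{1-s}2}+\sum_{K_0\le K<T}n_K^{\frac{1-s}2}K^{2-2s}\lesssim T^{2-2s+\varepsilon}.\tag{10}$$

**Step 3: the flux through null planes.** Take $K=T$. Then $\Box w=F(w)+\mathcal E$, where $\mathcal E=(f_1+f_2)_{\le T}-F(w)_{>T}$. By (7)–(10),
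$$\int_0^T\!\!\int|\mathcal E||\partial w|\lesssim T^{2-2s+2\varepsilon}.$$

Let $L=\partial_t+\partial_1$, $x'=(x_2,x_3)$ and $a=\arctan(t-x_1)$. We have $\Box=(\partial_t-\partial_1)L-\Delta_{x'}$ and $La=0$. Multiplying the equation by $aLw$ gives
$$\frac d{dt}\int a\Big(\frac{(Lw)^2+|\nabla_{x'}w|^2}2-\frac{\iota|w|^{p+1}}{p+1}\Big)dx=\int\frac{(Lw)^2}{1+(t-x_1)^2}\,dx+\int a\,\mathcal E\,Lw\,dx.$$
By (2), the integral on the left is $O(T^{2-2s})$. Since $s>\frac12$, a small choice of $\varepsilon$ yields
$$\int_0^T\!\!\int\frac{(Lu_{\le T})^2}{1+(t-x_1)^2}\,dx\,dt=o(T).$$

So there are $T_n\to\infty$ and intervals $[t_n,t_n+1]$ on which this integral tends to $0$. Translate by $(t_n,x(t_n))$ and pass to a subsequence. Since $x_1(t_n)-t_n$ is bounded, the limit is a $\mathcal K$-solution $\tilde u$ with $L\tilde u=0$ on a time interval.

**Step 4: contradiction.** On that interval $\tilde u=Q(x_1-t,x')$, with $-\Delta_{x'}Q=F(Q)$. Sobolev embedding and $\tilde u\in S$ give
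$$Q\in L^{3(p-1)/2}\cap L^{2(p-1)}\subset L^{p+1}.$$
For almost every $x_1$, the slice $q=Q(x_1,\cdot)$ lies in $L^{p+1}\cap L^{2(p-1)}(\mathbb R^2)$ and solves $-\Delta q=F(q)$. It is $C^2$ by elliptic regularity. Testing against $q$ times a large cutoff shows $\nabla q\in L^2$.

The two-dimensional Pohozaev identity now gives $\int|q|^{p+1}=0$. Thus $\tilde u=0$, contradicting $0\notin\mathcal K$. ∎

## 5. Consequences of finite energy

By Propositions 4–6, $\mathcal K$ is bounded in $\mathcal H^a$, where $a=\frac54$ if $p<5$ and $a=\frac23$ if $p>5$. In both cases $1$ lies strictly between $s$ and $a$. Hence $\mathcal K$ is compact in $\mathcal H^1$, and every $\mathcal K$-solution satisfies
$$D(t):=\|\vec u(t)\|_1^2\sim\lambda(t)^{2s-2}.$$

Also $F(u)\in L^1_{\rm loc}L^2$. For $p<5$ this follows from $\dot H^s\cap\dot H^{1+s}\subset L^{2p}$. For $p>5$, (L) gives $u\in L^q_{\rm loc}L^{2p}$ with $q=\frac{2p(p-1)}{p+3}>p$.

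Mollification therefore justifies the conservation laws
$$\partial_te-\operatorname{div}(u_t\nabla u)=0,\qquad\partial_t(-u_tu_j)+\operatorname{div}(u_j\nabla u)+\partial_j\mathcal L=0.\tag{11}$$
Here $u_j=\partial_ju$, $e=\frac12|\partial u|^2-\frac\iota{p+1}|u|^{p+1}$ and $\mathcal L=u_t^2-e$. The energy $E=\int e$ and the momentum $P=-\int u_t\nabla u$ are conserved.

**Proposition 7.** *Necessarily $\iota=1$ and $p>5$. Every $\mathcal K$-solution is global, with $E>0$ and $\lambda\sim1$. The vector $\ell=P/E$ satisfies $|\ell|<1$, and uniformly in $t_0$,*
$$x(t_0+T)-x(t_0)=\ell T+o(T)\qquad(T\to\infty).\tag{12}$$

*Proof.* Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$.

**Step 1: $E>0$ on $\mathcal K$.** We localize Levine's concavity argument [Le]. Suppose $\vec u(0)\in\mathcal K$ has $E\le0$. Then $\iota=1$ and $2\int|u|^{p+1}\ge(p+1)D$.

Take a standard cut of accuracy $\eta$ at time $0$, and put $b(t)=4\sqrt{R^2+t^2}$. By (3), the pair $(1-\zeta(2x/b))\vec u(t)$ is unchanged if $u$ is replaced by $v$. So it is $O(\eta)$ in $\mathcal H^s$. It is also $O(\lambda^{s-a})$ in $\mathcal H^a$. Interpolation, Hardy's inequality and (2) give
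$$\int_{|x|>b(t)}\Big(|\partial u|^2+\frac{u^2}{|x|^2}+|u|^{p+1}\Big)\le\varepsilon^2D(t)\qquad(t\in I),$$
where $\varepsilon\to0$ as $\eta\to0$.

Let $y(t)=\int\zeta(x/b(t))^2u^2\,dx$. It is positive, since the exterior region carries only part of $\int|u|^{p+1}$. Derivatives of the cutoff of order $j=1,2$ are $O(b^{-j})$ and are supported in $b\le|x|\le2b$. For small $\varepsilon$ we therefore have
$$y''=2\int(u_t^2-|\nabla u|^2+|u|^{p+1})+O(\varepsilon^2D)\ge6\|u_t\|_{L^2}^2+\tfrac{p-3}2D,$$
$$(y')^2\le y\big(5\|u_t\|_{L^2}^2+C\varepsilon^2D\big)\le\tfrac56\,yy''.$$
So $y^{-1/5}$ is positive and concave on $I$.

At a finite endpoint of $I$ we have $\lambda\to0$, so $u(t)\to0$ in $L^2_{\rm loc}$ and $y^{-1/5}\to\infty$. Concavity forbids this. Hence $I=\mathbb R$, and a positive concave function on $\mathbb R$ is constant. This contradicts $y''>0$.

By compactness, $E\sim1$ on $\mathcal K$. Now $E(\vec u)=\lambda(t)^{2s-2}E(\phi_t)$ and $s\ne1$. So every $\mathcal K$-solution has $\lambda\sim1$ and is global. Moreover
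$$\inf_t\int_t^{t+1}\!\!\int|u|^{p+1}>0,\tag{13}$$
since otherwise a limit of translates would be a $\mathcal K$-solution vanishing on a time interval.

**Step 2: virial identities.** The density $|\partial u|^2+|u|^{p+1}+u^6$ is uniformly tight around $x(t)$. By Lemma 1(a), $|x(t)-x(t_0)|\le C_0T$ on $[t_0,t_0+T]$ for $T\ge1$. Put $\zeta_T=\zeta\big((x-x(t_0))/(2C_0T)\big)$.

Let $\partial_tn+\operatorname{div}J=0$ be one of the laws (11), and test it against $(x_j-x_j(t_0))\zeta_T$. This weight differs from $x_j(t)-x_j(t_0)$ by $O(\min(|x-x(t)|,T))$. Its gradient is bounded and equals $e_j$ on $B(x(t),C_0T)$. Tightness gives
$$\big(x_j(t_0+T)-x_j(t_0)\big)\int n=\int_{t_0}^{t_0+T}\!\!\int J_j+o(T).\tag{14}$$
Taking $n=e$ proves (12).

Rotate so that $\ell=(\ell_1,0,0)$. Write $[f]=\lim T_n^{-1}\int_0^{T_n}\!\int f$, along a sequence $T_n\to\infty$ for which the limits below exist. Put
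$$W=\iota[|u|^{p+1}],\qquad m=\tfrac{p-1}{2(p+1)}W.$$

Tightness of $u^6$ gives $\int\zeta_Tuu_t=o(T)$. Differentiating this integral yields $[u_t^2]-[|\nabla u|^2]+W=0$. Hence $[\mathcal L]=-m$ and $[u_t^2]=E-m$. Taking $n=-u_tu_j$ in (14) gives
$$[u_j^2]=m+\ell_j^2E.$$
In particular $m=[u_2^2]\ge0$. By (13), $\iota=1$ and $W>0$.

Substituting these values into $[u_t^2]-[|\nabla u|^2]+W=0$ gives
$$(1-|\ell|^2)E=4m-W=\tfrac{p-3}{p+1}W>0.$$
So $|\ell|<1$. Finally, using $[u_tu_1]=-\ell_1E$,
$$0\le[(u_t+\ell_1u_1)^2]=(1-|\ell|^2)\big((1-|\ell|^2)E-m\big)=(1-|\ell|^2)\tfrac{p-5}{2(p+1)}W.$$
This excludes $p<5$. ∎

## 6. The focusing case $p>5$: localization near a line

By (12), $t+r-x(t)\cdot\omega\to\infty$ as $t\to\infty$, for every $(r,\omega)$. So every null plane is free. By Propositions 4 and 5, $\mathcal K$ is bounded in $\mathcal H^{2/3}\cap\mathcal H^{5/3}$.

Fix a $\mathcal K$-solution $u$. By interpolation, it is bounded and uniformly continuous on $\mathbb R^{1+3}$, and the functions $u(t,x(t)+\cdot)$ are precompact in $C_0(\mathbb R^3)$.

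Replace $x(t)$ by its piecewise linear interpolation with a large fixed time step. This changes it by $O(1)$. By (12), it is now Lipschitz with a constant $\beta<1$.

**Lemma 8.** *$|u(t,x)|\lesssim\langle x-x(t)\rangle^{-1}$.*

*Proof.* Fix $(t,x)$, and let $Z(y)=u(t-|x-y|,y)$ be the trace of $u$ on the backward light cone. We claim that, uniformly in $(t,x)$,
$$\|Z\|_{L^6}+\big\|Z/|x-\cdot|\big\|_{L^2}\le C.\tag{15}$$

For a free wave, the energy flux identity bounds the gradient of the trace in $L^2$ by the energy norm. So by the inequalities of Sobolev and Hardy and by Duhamel's formula, (15) holds for the trace of any $z$ with $\|\vec z(t_0)\|_1+\|\Box z\|_{L^1L^2}\lesssim1$.

This applies to $u$ on time intervals of bounded length. It also applies to the exterior solutions $v$ of standard cuts of a fixed accuracy. Indeed, (4) gives
$$\|\delta_hv\|_{L^3L^6}+\sup_t\|\delta_h\vec v\|_{2/3}\lesssim\min(1,|h|).$$
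Letting $h\to0$ bounds $\vec v$ in $\mathcal H^{5/3}$, hence $v$ in $L^\infty_{t,x}$. Letting $|h|\to\infty$ bounds $v$ in $L^3L^6$. Thus $\|F(v)\|_{L^1L^2}\lesssim1$.

Let the cut at each time $t'$ be supported in $B(x(t'),R)$. The function $t'\mapsto|x-x(t')|-(t-t')$ increases with slope at least $1-\beta$. Let $t_0$ and $t_1$ be the times at which it equals $-R$ and $R$. Then $t_1-t_0\lesssim1$.

By the triangle inequality, a point $(t',y)$ of the cone satisfies
$$|y-x(t_0)|\ge R+|t'-t_0|\ \text{ if }t'\le t_0,\qquad|y-x(t_1)|\ge R+|t'-t_1|\ \text{ if }t'\ge t_1.$$
On each of these two parts of the cone, $u$ equals an exterior solution by (3). This proves (15).

The first component of $U(T)\vec u(t-T)$ tends to $0$ uniformly as $T\to\infty$. This follows from dispersion and from precompactness modulo translations in $\mathcal H^s\cap\mathcal H^{8/5}$. Kirchhoff's formula therefore gives
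$$u(t,x)=\frac1{4\pi}\int\frac{F(Z(y))}{|x-y|}\,dy.\tag{16}$$

Let $\mu(d)=\sup\{|u(t,x)|:|x-x(t)|\ge d\}$, which tends to $0$ as $d\to\infty$. For $|x-x(t)|\ge d$, split (16) at $|x-y|=d/4$.

- The outer part is $\lesssim\|Z\|_{L^6}^5d^{-1/2}$.
- In the inner part $|Z|\le\mu(d/2)$, and $\int|Z|^4/|x-y|\,dy\le C$ by (15).

Hence $\mu(d)\le Cd^{-1/2}+C\mu(d/2)^{p-4}$. Since $p>5$, the last term is at most $\frac12\mu(d/2)$ for large $d$. Iteration gives $\mu(d)\lesssim\langle d\rangle^{-1/2}$.

Now suppose $\mu(d)\lesssim\langle d\rangle^{-\gamma}$, with $p\gamma>2$ and $p\gamma\ne3$. The map $y\mapsto z=y-x(t-|x-y|)$ is bi-Lipschitz, because $\beta<1$. So (16) gives
$$|u(t,x)|\lesssim\int\frac{\langle z\rangle^{-p\gamma}\,dz}{|z-(x-x(t))|}\lesssim\langle x-x(t)\rangle^{-\min(p\gamma-2,1)}.$$
The map $\gamma\mapsto p\gamma-2$ has the repelling fixed point $\alpha<\frac12$. So finitely many steps take us from $\gamma=\frac12$ to $\gamma=1$. If $p\gamma=3$ at some step, decrease $\gamma$ slightly. ∎

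**Lemma 9.** *$\sup_{t\in\mathbb R}|x(t)-\ell t|<\infty$.*

*Proof.* Write $F=F(u)$. By Lemma 8 and $\beta<1$, the null plane integrals
$$c(r,\omega)=\int_{\mathbb R}\mathcal RF(t,r+t,\omega)\,dt=\int F(y\cdot\omega-r,y)\,dy$$
converge absolutely and are bounded and continuous.

We have $\mathcal TU(-t)(0,F(t))=\partial_r\mathcal RF(t,r+t,\omega)$. So Lemma 1(b), used in both time directions, gives $\partial_rc=0$ and
$$\mathcal T\vec u(0)=\partial_rG,\qquad G(r,\omega)=\int_{-\infty}^0\mathcal RF(t,r+t,\omega)\,dt.\tag{17}$$

Integrate $c=c(\omega)$ in $r$ between the planes through $(0,x(0))$ and $(T,x(T))$. With $\Phi(T)=\int_0^T\!\int F$, we get for all $T\in\mathbb R$
$$c(\omega)\big(T-(x(T)-x(0))\cdot\omega\big)=\int\!\!\int_{(y-x(0))\cdot\omega}^{T+(y-x(T))\cdot\omega}F\,dt\,dy=\Phi(T)+O(1).\tag{18}$$
The error consists of two wedges, each bounded by $C\int|y|\langle y\rangle^{-p}dy$.

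Divide by $T$ and use (12). This shows that $q=c(\omega)(1-\ell\cdot\omega)$ does not depend on $\omega$.

*Case $q\ne0$.* Then (18) reads
$$T-x(T)\cdot\omega=(1-\ell\cdot\omega)\Phi(T)/q+O(1).$$
Adding this for $\omega$ and $-\omega$ gives $\Phi(T)/q=T+O(1)$. Hence $x(T)=\ell T+O(1)$.

*Case $q=0$.* We claim that
$$\sup_t\int|x-x(t)|^2|\partial u|^2dx<\infty.\tag{19}$$
All our bounds are invariant under translations, so it suffices to treat $t=0$ and $x(0)=0$.

For $r\le0$ use formula (17) for $G$. For $r\ge0$ use $G=-\int_0^\infty\mathcal RF(t,r+t,\omega)\,dt$, which holds because $c=0$. In both cases $|x|\ge|r|+|t|$ on the region of integration, so $|u|\lesssim\langle x\rangle^{-1}$ there. This gives $|G|\lesssim\langle r\rangle^{3-p}$.

The Radon transform commutes with rotations, and $\partial_r\mathcal RF=\mathcal R(\omega\cdot\nabla F)$. By Cauchy–Schwarz on each plane, and integrating over the relevant half-line,
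$$|r\partial_rG|+|\nabla_\omega G|\lesssim\int\mathcal R\big(\langle x\rangle^{2-p}|\nabla u|\big)(t,r+t,\omega)\,dt\lesssim\int\langle t\rangle^{3-p}\,\mathcal R\big(|\nabla u|^2\big)(t,r+t,\omega)^{1/2}dt.$$
By Minkowski's inequality, $G$, $r\partial_rG$ and $\nabla_\omega G$ are bounded in $L^2(\mathbb R\times S^2)$.

By (17), $z_\pm(\xi):=\hat u_t(0,\xi)\mp i|\xi|\hat u(0,\xi)$ equals $\hat G(\pm|\xi|,\pm\xi/|\xi|)$. Thus
$$\int\Big(|\nabla z_\pm|^2+\frac{|z_\pm|^2}{|\xi|^2}\Big)d\xi\le\iint\big(|\rho\,\partial_\rho\hat G|^2+|\nabla_\omega\hat G|^2+|\hat G|^2\big)d\rho\,d\omega\le C.$$
So $\hat u_t$ and $\xi\hat u$ are bounded in $H^1(\mathbb R^3)$, which proves (19).

By (19) and Lemma 8, $\int xe\,dx=Ex(t)+O(1)$. By (11), its derivative is $P=\ell E$. Since $E>0$, the lemma follows. ∎

## 7. Extraction of a stationary solution

The argument is modelled on proofs of the absence of embedded eigenvalues, going back to Kato and Agmon. We need an inequality whose constant does not depend on the frequency.

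**Lemma 10.** *Let $k\ne0$ be real and let $\tau\ge1$ be an integer. If $w,f\in L^2(\mathbb R^3)$ and $(\Delta+k^2)w=f$, then*
$$\tau\,\big\||x|^{\tau-1}w\big\|_{L^2}\le3\,\big\||x|^{\tau+1}f\big\|_{L^2}.$$

*Proof.* Assume the right side is finite. By orthogonality it suffices to treat one spherical harmonic, of degree $l$. Let $y(r)/r$ and $g(r)/r$ be the coefficients of $w$ and $f$. Then
$$y''+\big(k^2-l(l+1)r^{-2}\big)y=g,$$
and $y,y'\in L^2(0,\infty)$ because $w\in H^2$.

On $[1,\infty)$, the homogeneous equation has a basis of solutions asymptotic to $e^{\pm ikr}$, with bounded derivatives. Variation of constants from infinity gives a solution $y_0$ with
$$|y_0|+|y_0'|\le C_{k,l}\int_r^\infty|g|.$$
By Hardy's inequality, $r^\tau y_0$ and $r^\tau y_0'$ lie in $L^2(1,\infty)$. No nonzero homogeneous solution is in $L^2(1,\infty)$, so $y=y_0$.

Put $r=e^t$, $z=r^{\tau-1/2}y$, $\tilde g=r^{\tau+3/2}g$ and $\nu=l+\frac12$. Then $z$, $z'$ and $e^tz$ lie in $L^2(dt)$, and
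$$\tilde g=Az-2\tau z',\qquad A=\partial_t^2+\tau^2-\nu^2+k^2e^{2t}.$$
We integrate by parts. The boundary terms are integrable functions of $t$, so they vanish along suitable sequences. We obtain
$$\|\tilde g\|^2=\|Az\|^2+4\tau^2\|z'\|^2+4\tau\|ke^tz\|^2,$$
$$\langle Az,z\rangle=-\|z'\|^2+(\tau^2-\nu^2)\|z\|^2+\|ke^tz\|^2.$$
Since $|\tau^2-\nu^2|\ge\tau/2$, these identities give
$$\tfrac\tau2\|z\|^2\le\|\tilde g\|\|z\|+\tfrac1{4\tau}\|\tilde g\|^2.$$
Hence $\tau\|z\|\le3\|\tilde g\|$, which is the claim. ∎

### End of the proof of Theorem 1

**The rest frame.** Rotate so that $\ell=(\ell_1,0,0)$. Put $\gamma=(1-\ell_1^2)^{-1/2}$ and
$$\tilde u(t,x)=u\big(\gamma(t+\ell_1x_1),\,\gamma(x_1+\ell_1t),\,x_2,\,x_3\big).$$
This is a uniformly continuous distributional solution of (1). By Lemmas 8 and 9, $|\tilde u|\lesssim\langle x\rangle^{-1}$. Since $\partial u\in L^\infty_tL^2_x$, a change of variables gives
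$$\int_0^T\!\!\int_{|x|<b}|\tilde u_t|^2\le C(T+b)\qquad(T,b>0).\tag{20}$$

Let $\Omega$ be the closure of the time translates of $\tilde u$ under locally uniform convergence. It is a compact metric space of solutions, all bounded by $C\langle x\rangle^{-1}$. By (13) and the decay, every time translate has modulus at least $c>0$ somewhere in a fixed compact set. So $0\notin\Omega$.

**An invariant measure.** Let $\mathbb P$ be a weak limit, along some $T_n\to\infty$, of the averages over $t\in[0,T_n]$ of the Dirac masses at $\tilde u(\cdot+t,\cdot)$. This probability measure on $\Omega$ is invariant under time translation (the Krylov–Bogolyubov construction).

Time translations act on the separable space $H=L^2(\Omega,\mathbb P)$ as a strongly continuous unitary group. By the spectral theorem we may identify $H$ with some $L^2(\Sigma)$, so that the group is multiplication by $e^{itk}$ for a real function $k$ on $\Sigma$.

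Fix $h\in\mathbb R$. Define $\mathbf w,\mathbf f:\mathbb R^3\to H$ by
$$\mathbf w(x)(z)=z(h,x)-z(0,x),\qquad\mathbf f(x)(z)=F(z(h,x))-F(z(0,x)),\qquad z\in\Omega.$$
By (20), $\int_{|x|<b}\|\mathbf w\|_H^2\le Ch^2$ for every $b$. So $\mathbf w\in L^2(\mathbb R^3;H)$. Also
$$\|\mathbf f(x)\|_H\le C_1\langle x\rangle^{-3}\|\mathbf w(x)\|_H.\tag{21}$$

Every $z\in\Omega$ solves (1), so $\Box(e^{itk}\mathbf w)=e^{itk}\mathbf f$ as $H$-valued distributions. Test against a countable dense family of products of functions of $t$ and of $x$. This gives
$$-(\Delta+k^2)\mathbf w=\mathbf f$$
at almost every point of $\Sigma$. Where $k=0$ we have $\mathbf w=0$, since $\mathbf w$ contains the factor $e^{ihk}-1$.

Apply Lemma 10 where $k\ne0$, square, integrate over $\Sigma$, and use (21). In $L^2(\mathbb R^3;H)$ we obtain
$$\tau\big\||x|^{\tau-1}\mathbf w\big\|\le3C_1\big\||x|^{\tau+1}\langle x\rangle^{-3}\mathbf w\big\|\qquad(\tau=1,2,\dots).$$
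The weight on the right is at most $\langle x\rangle^{\tau-2}$, so by induction all these norms are finite. That weight is also at most $|x|^{\tau-1}$. Taking $\tau>3C_1$ gives $\mathbf w=0$.

**Conclusion.** This holds for every rational $h$, so $\mathbb P$-almost every $z\in\Omega$ is independent of time. We obtain $Q\ne0$ with
$$-\Delta Q=|Q|^{p-1}Q,\qquad|Q|\lesssim\langle x\rangle^{-1}.$$
Elliptic estimates give $Q\in C^2$ and $|\nabla Q|\lesssim\langle x\rangle^{-2}$. Multiplying the equation by $Q$ and by $x\cdot\nabla Q$ yields
$$\int|\nabla Q|^2=\int|Q|^{p+1},\qquad\frac12\int|\nabla Q|^2=\frac3{p+1}\int|Q|^{p+1}.$$
Since $p\ne5$, this forces $Q=0$, a contradiction. Theorem 1 is proved, and Theorem 2 follows by (R). ∎
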